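\documentclass[a4paper, 11pt, reqno]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}
\numberwithin{equation}{section}
\usepackage[bookmarks=false]{hyperref}

\title[Dense exact subalgebras and amalgamated free products]{Dense Exact C$^{*}$-Subalgebras and Amalgamated Free Products of Von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\id}{\operatorname{id}}
\newcommand{\nor}{\mathrm{nor}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
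\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We show that every weakly exact von Neumann algebra with separable predual contains an ultraweakly dense exact C$^{*}$-subalgebra, answering a question of Ozawa. This remains true for preduals of density character $\aleph_1$, and fails for an injective II$_1$ factor at $\aleph_2$. We also show that weak exactness is preserved by amalgamated free products with respect to arbitrary nondegenerate normal conditional expectations. Up to density character $\aleph_1$, these products are therefore generated by exact C$^{*}$-algebras. The dense subalgebras are built from quasicentral approximate units and cones of representations.
\end{abstract}

\maketitle

\section{Introduction}

Kirchberg \cite{Kir95a} defined weak exactness as the von Neumann algebraic counterpart of exactness. He proved that a von Neumann algebra is weakly exact whenever it is \emph{semiexact}, that is, whenever it contains an ultraweakly dense exact C$^{*}$-subalgebra. Ozawa obtained a partial converse in \cite[Theorem 2]{Oza07}: if $M$ is weakly exact with separable predual, then there are an exact operator system $S$ and normal u.c.p.\ (unital completely positive) maps $M\to S^{**}\to M$ whose composition is the identity. He asked whether $S$ can be taken to be an exact C$^{*}$-algebra, and the second map a $*$-homomorphism. This amounts to asking whether $M$ is semiexact. The answer is positive for group von Neumann algebras \cite[Corollary 3]{Oza07}. To our knowledge the general case has remained open.

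In the absence of such a converse, the permanence properties of exactness have had to be established again for weak exactness. Dykema \cite{Dyk04} proved that reduced amalgamated free products of exact C$^{*}$-algebras are exact, assuming only that the conditional expectations are nondegenerate; see also \cite{DS01}. For von Neumann algebras, Isono \cite{Iso13} treated tensor products, crossed products by exact groups, increasing unions and certain free products. Ding and Peterson \cite{DP23} characterized weak exactness by a relative form of nuclear embeddability, and deduced that it passes to free products. Toyosawa \cite[Theorem 1.1]{Toy24} then proved that an amalgamated free product of weakly exact $\sigma$-finite von Neumann algebras, with respect to faithful normal conditional expectations, is weakly exact. Toyosawa and Yang \cite{TY25} developed this method to study relative biexactness, and observed that it does not depend on $\sigma$-finiteness. These arguments do not produce a dense exact C$^{*}$-subalgebra.

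In this paper, we strengthen the conclusion of Toyosawa's theorem to semiexactness, in the largest possible range of cardinalities, and we weaken its hypotheses to those of Dykema's theorem. By the \emph{density character} of a von Neumann algebra we mean the least cardinality of a norm dense subset of its predual.

\begin{thm}\label{thm: afp}
Let $M_i$, $i\in I$, be von Neumann algebras with a common unital von Neumann subalgebra $B$ and nondegenerate normal conditional expectations $E_i\colon M_i\to B$. Let $M=\overline{*}_B(M_i,E_i)_{i\in I}$.
\begin{enumerate}
\item $M$ is weakly exact if and only if every $M_i$ is weakly exact.
\item If every $M_i$ is weakly exact and $M$ has density character at most $\aleph_1$, then $M$ contains an ultraweakly dense exact C$^{*}$-subalgebra.
\item In (2), $\aleph_1$ cannot be replaced by $\aleph_2$, even for a tracial free product of two injective von Neumann algebras.
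\end{enumerate}
\end{thm}

The size condition in (2) holds, for instance, when $I$ is countable and every $M_i$ has separable predual. The main ingredient is the following positive answer to Ozawa's question.

\begin{thm}\label{thm: dense exact}
Let $M$ be a weakly exact von Neumann algebra.
\begin{enumerate}
\item If $M$ has density character at most $\aleph_1$, in particular if $M_*$ is separable, then $M$ contains an ultraweakly dense exact C$^{*}$-subalgebra.
\item Suppose that $M$ is $\sigma$-finite, of any density character. Let $D\subset M$ be a separable exact C$^{*}$-subalgebra and let $S\subset M$ have cardinality at most $\aleph_1$. Then there is an exact C$^{*}$-algebra $A$ with $D\subset A\subset M$ and $S\subset A''$. If $S$ is countable, then $A$ can be taken separable.
\end{enumerate}
\end{thm}

Beyond $\aleph_1$ the answer is negative. No additional set-theoretic axiom is needed.

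\begin{thm}\label{thm: counterexample}
There is an injective II$_1$ factor $\cR$ of density character $\aleph_2$ that has no ultraweakly dense exact C$^{*}$-subalgebra. The same is true of every von Neumann algebra that contains $\cR$ unitally and admits a normal conditional expectation onto $\cR$.
\end{thm}

The proof of Theorem \ref{thm: dense exact} starts from the telescoping construction in \cite{Oza07}. That construction yields only an operator system, because its connecting maps are not multiplicative. We instead perturb a sequence of generators by maps $x\mapsto fxf$, where $f$ is quasicentral and strongly close to $1$. As in Voiculescu's proof that cones are quasidiagonal \cite{Voi91}, words in the perturbed generators are controlled by words in the scaled generators $tx$, $0\leqslant t\leqslant 1$. Scaling twice is the same as scaling once, so this control survives infinitely many perturbations. The limiting generators then generate a quotient of an exact C$^{*}$-algebra, which is exact by Kirchberg's theorem \cite{Kir95b}.

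Theorem \ref{thm: counterexample} combines Wassermann's obstruction to exactness \cite{Was76} with a counting argument. The threshold between $\aleph_1$ and $\aleph_2$ also occurs in the work of Farah and Katsura on AF algebras \cite{FK10}. Suzuki showed that an injective II$_1$ factor of density character $\aleph_1$ is generated by an increasing net of matrix subalgebras \cite[Proposition 4.2]{Suz18}, and Theorem \ref{thm: counterexample} shows that this fails at $\aleph_2$. For Theorem \ref{thm: afp}(1) we use a version of Hasegawa's universal property of the first-letter projections \cite{Has16}, together with the observation from \cite{Toy24} that creation operators preserve normal vectors.

Theorem \ref{thm: dense exact} transfers the known permanence properties of weak exactness to semiexactness. We record two instances.

\begin{cor}\label{cor: permanence}
Let $M$ be a semiexact von Neumann algebra with separable predual. Then the range of every normal conditional expectation on $M$ is semiexact, and so is every HNN extension of $M$ with respect to faithful normal conditional expectations. In particular, if $\Gamma$ is a countable exact group, then every von Neumann subalgebra of $L\Gamma$ is semiexact.
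\end{cor}

\section{Preliminaries}

We write $\odot$ for the algebraic tensor product and $\otimes$ for the minimal one. The abbreviation c.c.p.\ means contractive completely positive. For a projection $P$ we put $P^\perp=1-P$. Representations of unital algebras are taken to be unital.

\subsection{Amalgamated free product}\label{sec: afp}

We refer to \cite[Section 4.7]{BO08} for the following construction. Let $A_i$, $i\in I$, be unital C$^{*}$-algebras with a common unital C$^{*}$-subalgebra $D$ and conditional expectations $E_i\colon A_i\to D$. Let $\cE_i$ be the Hilbert $D$-module obtained from $A_i$ and the inner product $E_i(x^*y)$, and write $\hat x$ for the image of $x\in A_i$. We assume that $E_i$ is \emph{nondegenerate}, which means that $A_i$ acts faithfully on $\cE_i$. This is weaker than faithfulness of $E_i$, as a vector state on $\BB(\cH)$ shows.

Put $A_i^o=\ker E_i$ and $\cE_i^o=\cE_i\ominus \hat 1D$. A \emph{reduced word} is a product $x_1\cdots x_n$ with $n\geqslant1$, $x_k\in A_{i_k}^o$ and $i_k\neq i_{k+1}$ for all $k$. Let
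\[
\cF=D\oplus\bigoplus_{n\geqslant1}\cF_n,\qquad \cF_n=\bigoplus_{i_1\neq\cdots\neq i_n}\cE_{i_1}^o\otimes_D\cdots\otimes_D\cE_{i_n}^o ,
\]
and let $P_i$ be the projection onto the summands with $i_1=i$. The algebra $A_i$ acts on $\cF$ through the identification $\cF\simeq\cE_i\otimes_DP_i^\perp\cF$. These actions generate the \emph{reduced amalgamated free product} $A=*_D(A_i,E_i)_{i\in I}$, which is the closed span of $D$ and the reduced words. The projections $P_i$ are mutually orthogonal, commute with $D$, and satisfy
\begin{equation}\label{eqn: first letter}
P_i^\perp xP_i^\perp=E_i(x)P_i^\perp,\qquad x\in A_i.
\end{equation}
Compression to $D\subset\cF$ gives a conditional expectation $E\colon A\to D$ vanishing on all reduced words. Compression to $\cE_i\subset \cF$ gives a conditional expectation $E_{A_i}\colon A\to A_i$ vanishing on the reduced words that involve an index other than $i$.

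If $Q$ is a unital C$^{*}$-algebra and $\cE$ is a Hilbert module, then $\BB(\cE)\otimes Q$ acts faithfully on the exterior tensor product $\cE\otimes Q$ \cite[Chapter 4]{Lan95}. Applying this to $\cE_i$ and $\cF$, we see that $E_i\otimes\id_Q$ is nondegenerate and that
\begin{equation}\label{eqn: tensor}
*_{D\otimes Q}(A_i\otimes Q,E_i\otimes\id_Q)_{i\in I}=A\otimes Q.
\end{equation}

Now let $B\subset M_i$ and $E_i$ be as in Theorem \ref{thm: afp}. The C$^{*}$-algebra $A=*_B(M_i,E_i)_{i\in I}$ acts faithfully on the Hilbert space $\cF\otimes_BL^2B$, and we define $M=\overline{*}_B(M_i,E_i)_{i\in I}$ to be its bicommutant. In the faithful $\sigma$-finite case this is the algebra considered in \cite{Toy24}. Since the expectations are normal, so are the inclusions $M_i\subset M$. Compression to $\cE_i\otimes_BL^2B$, where $M_i$ acts faithfully and normally, gives a normal conditional expectation from $M$ onto $M_i$.

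\subsection{Exactness and weak exactness}

We use the following standard facts about exact C$^{*}$-algebras, which can be found in \cite{BO08}. A C$^{*}$-algebra is exact if and only if it has a faithful representation that is a nuclear map into $\BB(\cH)$. In that case all its c.c.p.\ maps into any $\BB(\cK)$ are nuclear. Exactness passes to subalgebras, minimal tensor products, closures of directed unions and split extensions. By a theorem of Kirchberg \cite{Kir95b}, it also passes to quotients.

We also use quasicentral approximate units \cite{Arv77}: an ideal in a C$^{*}$-algebra has an approximate unit of positive contractions that asymptotically commutes in norm with every element of the algebra.

Let $A$ be a unital ultraweakly dense C$^{*}$-subalgebra of a von Neumann algebra $M\subset\BB(\cH)$. Following \cite{Iso13}, $A$ is \emph{weakly exact in $M$} if the following holds for every ideal $J$ in a unital C$^{*}$-algebra $C$. Whenever a representation $\pi$ of $A\otimes C$ vanishes on $A\otimes J$, and $\pi|_A$ extends normally to $M$, the induced representation $\widetilde\pi$ of $A\odot(C/J)$ is min-continuous. The algebra $M$ is \emph{weakly exact} if this holds for $A=M$. Injective von Neumann algebras are weakly exact, and so are semiexact ones \cite{Kir95a}. Weak exactness passes to corners and to ranges of normal conditional expectations; see \cite{Oza07} and \cite[Chapter 14]{BO08}.

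For $\omega\in M_*^+$ and $T\in\BB(\cH)$, put
\[
s_\omega(T)=\inf\big\{\omega(a^*a)^{1/2}\,\|y\|\,\omega(b^*b)^{1/2}\big\},
\]
where the infimum is over all factorizations $T=a^*yb$ with $n\geqslant 1$, $a,b\in\mathbb{M}_{n,1}(A)$ and $y\in\mathbb{M}_n(\BB(\cH))$. We need one implication of the characterization of Ding and Peterson.

\begin{thm}[{\cite[Theorem 5.1]{DP23}}]\label{thm: DP}
If $A$ is weakly exact in $M$, then there are nets of c.c.p.\ maps $\phi_\lambda\colon A\to\mathbb{M}_{k(\lambda)}(\mathbb{C})$ and $\psi_\lambda\colon\mathbb{M}_{k(\lambda)}(\mathbb{C})\to\BB(\cH)$ such that $s_\omega(\psi_\lambda\phi_\lambda(x)-x)\to0$ for all $x\in A$ and $\omega\in M_*^+$.
\end{thm}

It is shown in \cite[Section 3]{DP23} that such errors become small in norm after a suitable compression. We need the compression to be quasicentral as well.

\begin{lem}\label{lem: cutoff}
Suppose that $A$ is weakly exact in $M\subset\BB(\cH)$. Let $G\subset A$ be a finite set of contractions, let $\delta>0$, and let $\mathcal{V}$ be a strong neighborhood of $1$. Then there are c.c.p.\ maps $\phi\colon A\to\mathbb{M}_k(\mathbb{C})$ and $\psi\colon\mathbb{M}_k(\mathbb{C})\to\BB(\cH)$, and a positive contraction $f\in A\cap\mathcal{V}$, such that
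\[
\|[f,x]\|\leqslant\delta\quad\text{and}\quad\|f(\psi\phi(x)-x)f\|\leqslant\delta,\qquad x\in G.
\]
\end{lem}

\begin{proof}
Fix $\omega\in M_*^+$. By Theorem \ref{thm: DP} and rescaling, there are c.c.p.\ maps $\phi_\omega,\psi_\omega$ and factorizations $\psi_\omega\phi_\omega(x)-x=a_x^*y_xb_x$, $x\in G$, such that $\|y_x\|\leqslant\delta/2$ and
\[
\omega(c)\leqslant 1,\qquad\text{where } c=\sum_{x\in G}(a_x^*a_x+b_x^*b_x)\in A.
\]
Put $g_\omega=(1+c)^{-1/2}$. Then $a_xg_\omega$ and $b_xg_\omega$ are contractions, so
\[
\|g_\omega(\psi_\omega\phi_\omega(x)-x)g_\omega\|\leqslant\delta/2,\qquad x\in G.
\]
Moreover $0\leqslant1-g_\omega\leqslant c$, and hence $\omega(1-g_\omega)\leqslant1$. Regard $M_*^+$ as a directed set with its usual order. If $\omega\geqslant n\omega_0$, then $\omega_0(1-g_\omega)\leqslant1/n$. Thus $g_\omega\to1$ strongly.

Let $\mathcal{I}\subset\ell^\infty(M_*^+,A)$ be the C$^{*}$-algebra of bounded nets that converge $*$-strongly to $0$. It is an ideal in $\mathcal{I}+A$, where $A$ is embedded as the constant nets, and it contains $(1-g_\omega)_\omega$. A quasicentral approximate unit provides a positive contraction $(1-f_\omega)_\omega\in\mathcal{I}$ such that
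\[
\|[f_\omega,x]\|\leqslant\delta,\qquad \|f_\omega-f_\omega g_\omega\|\leqslant\delta/8
\]
for all $\omega$ and all $x\in G$. Since $\|\psi_\omega\phi_\omega(x)-x\|\leqslant2$, we obtain $\|f_\omega(\psi_\omega\phi_\omega(x)-x)f_\omega\|\leqslant\delta$. Finally, $f_\omega\in\mathcal{V}$ for large $\omega$.
\end{proof}

\subsection{Cones of representations}\label{sec: cones}

Fix a separable unital C$^{*}$-algebra $D$, generated by self-adjoint contractions $d_1,d_2,\dots$. Let $\cU$ be the universal unital C$^{*}$-algebra generated by a unital copy of $D$ and self-adjoint contractions $X_1,X_2,\dots$. We call the $d_j$ and $X_j$ \emph{letters}, and their finite products \emph{monomials}. The monomials span a dense $*$-subalgebra of $\cU$. For a monomial $w$, let $|w|$ be the number of its letters of the form $X_j$.

For $0\leqslant t\leqslant1$, let $\gamma_t$ be the endomorphism of $\cU$ that fixes $D$ and sends each $X_j$ to $tX_j$. Write $\cL(\cH)=\ell^\infty([0,1],\BB(\cH))$. The \emph{cone} of a representation $\pi\colon\cU\to\BB(\cH_\pi)$ is the $*$-homomorphism
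\[
\widehat\pi\colon\cU\to C([0,1],\pi(\cU))\subset\cL(\cH_\pi),\qquad\widehat\pi(y)(t)=\pi(\gamma_t(y)).
\]
Thus $\widehat\pi(w)(t)=t^{|w|}\pi(w)$ for a monomial $w$, with the convention $0^0=1$.

Let $F$ be a finite set of monomials and $\eps>0$. For representations $\pi$ and $\sigma$ of $\cU$, we write $\pi\prec_{F,\eps}\sigma$ if there is a c.c.p.\ map $\Theta\colon\cL(\cH_\sigma)\to\BB(\cH_\pi)$ such that
\[
\|\Theta(\widehat\sigma(w))-\pi(w)\|\leqslant\eps,\qquad w\in F.
\]
This relation depends only on the values of $\pi$ and $\sigma$ on $F$. Given such a $\Theta$, define a c.c.p.\ map $\widehat\Theta\colon\cL(\cH_\sigma)\to\cL(\cH_\pi)$ by $\widehat\Theta(y)(s)=\Theta\big(t\mapsto y(st)\big)$. Since $\widehat\Theta(\widehat\sigma(w))(s)=s^{|w|}\Theta(\widehat\sigma(w))$, we have
\begin{equation}\label{eqn: cone map}
\|\widehat\Theta(\widehat\sigma(w))-\widehat\pi(w)\|\leqslant\eps,\qquad w\in F.
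\end{equation}
Composing maps, we obtain
\begin{equation}\label{eqn: transitive}
\pi_1\prec_{F,\eps}\pi_2\ \text{ and }\ \pi_2\prec_{F,\eps'}\pi_3\quad\Longrightarrow\quad\pi_1\prec_{F,\eps+\eps'}\pi_3.
\end{equation}

For a positive contraction $f\in\BB(\cH_\pi)$, let $\pi_f$ be the representation that agrees with $\pi$ on $D$ and sends each $X_j$ to $f\pi(X_j)f$. Given $L\geqslant 1$, put
\[
\chi_l(t)=\max\{0,1-|Lt-l|\},\qquad f_l=\chi_l(f^2)^{1/2},\qquad 0\leqslant l\leqslant L.
\]
Then $\sum_lf_l^2=1$. For $l\geqslant1$ we have $\chi_l(t)\leqslant Lt$, so $f_l^2\leqslant Lf^2$ and
\begin{equation}\label{eqn: away from zero}
\|f_lTf_l\|\leqslant L\|fTf\|,\qquad T\in\BB(\cH_\pi),\quad 1\leqslant l\leqslant L.
\end{equation}

\begin{lem}\label{lem: partition}
Let $F$ be a finite set of monomials and $\eps>0$. There are $L\geqslant1$ and $\delta>0$ with the following property. If $\pi$ is a representation of $\cU$ and $f$ is a positive contraction with $\|[f,\pi(y)]\|\leqslant\delta$ for every letter $y$ occurring in $F$, then for all $w\in F$,
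\[
\big\|\pi_f(w)-\pi(w)f^{2|w|}\big\|\leqslant\eps,\qquad
\Big\|\pi_f(w)-\sum_{l=0}^Lf_l\,\widehat\pi(w)(l/L)\,f_l\Big\|\leqslant\eps.
\]
\end{lem}

\begin{proof}
Choose $L$ with $|w|/L\leqslant\eps/3$ for $w\in F$. The function $\sum_l(l/L)^{|w|}\chi_l$ is the piecewise linear interpolation of $t^{|w|}$, so
\[
\Big\|f^{2|w|}-\sum_l(l/L)^{|w|}f_l^2\Big\|\leqslant\eps/3.
\]
Moving the copies of $f$ to the right, one letter at a time, gives $\|\pi_f(w)-\pi(w)f^{2|w|}\|\leqslant\eps/3$ for small $\delta$. Approximating the functions $t\mapsto\chi_l(t^2)^{1/2}$ uniformly by polynomials gives $\sum_l\|[f_l,\pi(w)]\|\leqslant\eps/3$ for small $\delta$. In both cases $\delta$ depends only on $F$, $L$ and $\eps$. The three estimates together prove the lemma.
\end{proof}

\section{Dense exact subalgebras of weakly exact von Neumann algebras}

In the next lemma and theorem, $A$ is a unital ultraweakly dense C$^{*}$-subalgebra of $M\subset\BB(\cH)$ that is weakly exact in $M$, and $D\subset A$ is a separable exact C$^{*}$-subalgebra containing the unit. We keep the notation of Section \ref{sec: cones}. The lemma places a representation with exact range between a given representation and a small perturbation of it.

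\begin{lem}\label{lem: step}
Let $\pi\colon\cU\to A\subset\BB(\cH)$ be a $*$-homomorphism that is the identity on $D$. Let $F$ be a finite set of monomials, let $\eps>0$, and let $\mathcal{V}$ be a strong neighborhood of $1$. Then there are a positive contraction $f\in A\cap\mathcal{V}$ and a representation $\sigma$ of $\cU$ such that $\sigma(\cU)$ is exact and
\[
\pi_f\prec_{F,\eps}\sigma\prec_{F,\eps}\pi.
\]
\end{lem}

\begin{proof}
Take $L$ and $\delta$ from Lemma \ref{lem: partition} for $F$ and $\eps/4$. By Lemma \ref{lem: cutoff}, there are c.c.p.\ maps $\phi\colon A\to\mathbb{M}_k(\mathbb{C})$ and $\psi\colon\mathbb{M}_k(\mathbb{C})\to\BB(\cH)$, and a positive contraction $f\in A\cap\mathcal{V}$, such that $\|[f,\pi(y)]\|\leqslant\delta$ for every letter $y$ occurring in $F$ and
\begin{equation}\label{eqn: compressed error}
\big\|f\big(\psi\phi(\pi(w))-\pi(w)\big)f\big\|\leqslant\frac{\eps}{4L^2},\qquad w\in F.
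\end{equation}

By Stinespring's theorem, $\phi=V^*\rho(\,\cdot\,)V$ for a representation $\rho\colon A\to\BB(\cK)$ and a contraction $V\colon\mathbb{C}^k\to\cK$. Replace $\rho$ by an infinite multiple of $\rho\oplus\id$. Then $\rho$ is faithful, $\rho(A)\cap\mathbb{K}(\cK)=\{0\}$, and there is an isometry $W\colon\cH\to\cK$ with $W^*\rho(x)W=x$ for $x\in A$. Since $V$ has finite rank, a quasicentral approximate unit of $\mathbb{K}(\cK)$ provides a compact positive contraction $h$ such that
\[
\|[h,\rho(\pi(y))]\|\leqslant\delta,\qquad\|h^{2|w|}V-V\|\leqslant\eps/4
\]
for all letters $y$ occurring in $F$ and all $w\in F$. Define
\[
\sigma=(\rho\circ\pi)_h.
\]
The range of $\sigma$ lies in $\rho(D)+\mathbb{K}(\cK)$, which is a split extension of $D$ by $\mathbb{K}(\cK)$. Hence $\sigma(\cU)$ is exact.

By Arveson's theorem, $\rho$ extends to a u.c.p.\ map $\overline\rho\colon\BB(\cH)\to\BB(\cK)$. Put $h_l=\chi_l(h^2)^{1/2}$. By Lemma \ref{lem: partition} applied to $\rho\circ\pi$ and $h$, the u.c.p.\ map
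\[
\cL(\cH)\ni y\mapsto\sum_{l=0}^Lh_l\,\overline\rho(y(l/L))\,h_l\in\BB(\cK)
\]
sends $\widehat\pi(w)$ to within $\eps/4$ of $\sigma(w)$ for $w\in F$. Therefore $\sigma\prec_{F,\eps}\pi$.

For the other relation, define a c.c.p.\ map $\Theta\colon\cL(\cK)\to\BB(\cH)$ by
\[
\Theta(y)=f_0W^*y(0)Wf_0+\sum_{l=1}^Lf_l\,\psi\big(V^*y(l/L)V\big)f_l.
\]
Fix $w\in F$. Since $\gamma_0(w)\in D$ and $\sigma$ agrees with $\rho\circ\pi$ on $D$, we have $W^*\widehat\sigma(w)(0)W=\widehat\pi(w)(0)$. The first estimate of Lemma \ref{lem: partition} and the choice of $h$ give
\[
\|V^*\sigma(w)V-\phi(\pi(w))\|\leqslant\eps/2.
\]
The map $\sum_{l\geqslant1}(l/L)^{|w|}f_l\psi(\,\cdot\,)f_l$ is contractive, so $\Theta(\widehat\sigma(w))$ lies within $\eps/2$ of
\[
f_0\,\widehat\pi(w)(0)f_0+\sum_{l=1}^L(l/L)^{|w|}f_l\,\psi\phi(\pi(w))\,f_l.
\]
By \eqref{eqn: away from zero} and \eqref{eqn: compressed error}, this operator lies within $\eps/4$ of $\sum_{l=0}^Lf_l\,\widehat\pi(w)(l/L)f_l$. By Lemma \ref{lem: partition}, the latter lies within $\eps/4$ of $\pi_f(w)$. Thus $\pi_f\prec_{F,\eps}\sigma$.
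\end{proof}

We now iterate the lemma. The projection $z$ in the next statement is needed only when $\varphi$ is not faithful.

\begin{thm}\label{thm: local}
Let $S\subset M$ be countable and let $\varphi$ be a normal state on $M$. Then there are a projection $z\in M$ commuting with $D\cup S$, with $\varphi(z)=1$, and a separable exact C$^{*}$-algebra $A_\infty$ such that $Dz\subset A_\infty\subset zMz$ and the ultraweak closure of $A_\infty$ contains $Sz$.
\end{thm}

\begin{proof}
We represent $M$ so that $\varphi$ is given by a unit vector $\xi\in\cH$. We may assume that $S$ is a nonempty set of self-adjoint contractions. List it as $s_1,s_2,\dots$, with each element repeated infinitely often. Let $F_m$ be the set of monomials consisting of at most $m$ letters from $d_1,\dots,d_m,X_1,\dots,X_m$.

We construct recursively $*$-homomorphisms $\pi_m\colon\cU\to A$ that are the identity on $D$, representations $\sigma_m$ of $\cU$ with exact range, and finite sets $\Xi_m\subset\cH$. Start with $\pi_0(X_j)=0$ for all $j$, and $\Xi_1=\{\xi\}$. Suppose that $\pi_{m-1}$ and $\Xi_m$ are given. By Kaplansky's density theorem, there is a self-adjoint contraction $a_m\in A$ with
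\begin{equation}\label{eqn: new generator}
\|(a_m-s_m)\eta\|\leqslant2^{-m},\qquad\eta\in\Xi_m.
\end{equation}
Let $\pi_m'$ send $X_m$ to $a_m$ and agree with $\pi_{m-1}$ on all other letters. Apply Lemma \ref{lem: step} to $\pi_m'$, with $\mathcal{V}$ sufficiently small, and put $\pi_m=(\pi_m')_f$. We obtain $\sigma_m$ such that
\begin{gather}
\pi_m\prec_{F_m,2^{-m}}\sigma_m\prec_{F_m,2^{-m}}\pi_m',\label{eqn: sandwich}\\
\|(\pi_m(X_j)-\pi_m'(X_j))\eta\|\leqslant2^{-m},\qquad j\leqslant m,\ \eta\in\Xi_m.\label{eqn: small move}
\end{gather}
To complete the step, put
\[
G_m=\{d_j,\ s_j,\ \pi_k(X_j):j\leqslant k\leqslant m\},\qquad\Xi_{m+1}=\Xi_m\cup G_m\Xi_m.
\]

Let $z\in M$ be the projection onto the closed span of $\bigcup_mM'\Xi_m$. Then $z\xi=\xi$. The range of $z$ is invariant under the self-adjoint operators in $\bigcup_mG_m$, so $z$ commutes with them. By \eqref{eqn: small move}, for each $j$ the sequence $(\pi_m(X_j)z)_m$ converges strongly to a self-adjoint contraction $x_j\in zMz$. Together with \eqref{eqn: new generator}, the same estimate gives
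\[
\|(x_j-s_jz)\eta\|\leqslant3\cdot2^{-j},\qquad\eta\in\Xi_j.
\]
Hence every element of $Sz$ is the strong limit of a subsequence of $(x_j)_j$. Define $\pi_\infty\colon\cU\to zMz$ by $\pi_\infty(d)=dz$ for $d\in D$ and $\pi_\infty(X_j)=x_j$. It remains to show that $A_\infty=\pi_\infty(\cU)$ is exact.

Consider the $*$-homomorphism
\[
\Sigma=(\widehat\sigma_n)_{n\geqslant1}\colon\cU\to\prod_{n\geqslant1}\cL(\cH_{\sigma_n})\subset\BB(\cK),
\]
where the product is represented faithfully on a Hilbert space $\cK$. We claim that $\Sigma(\cU)$ is exact. For $k>m$, the representations $\pi_k'$ and $\pi_{k-1}$ agree on $F_m$. Therefore \eqref{eqn: sandwich} and \eqref{eqn: transitive} give
\[
\sigma_n\prec_{F_m,\,3\cdot2^{-m}}\sigma_m\qquad\text{for all }n>m.
\]
Let $\widehat\Theta_{n,m}\colon\cL(\cH_{\sigma_m})\to\cL(\cH_{\sigma_n})$ be the corresponding c.c.p.\ maps in \eqref{eqn: cone map}. The algebra $\mathcal{T}_m=\bigoplus_{n\leqslant m}C([0,1],\sigma_n(\cU))$ is exact, so the c.c.p.\ map $\Psi_m\colon\mathcal{T}_m\to\BB(\cK)$ given by
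\[
\Psi_m(y_1,\dots,y_m)=\big(y_1,\dots,y_m,\widehat\Theta_{m+1,m}(y_m),\widehat\Theta_{m+2,m}(y_m),\dots\big)
\]
is nuclear. Let $\Phi_m\colon\Sigma(\cU)\to\mathcal{T}_m$ be the projection onto the first $m$ coordinates. Then
\[
\|\Psi_m\Phi_m(\Sigma(w))-\Sigma(w)\|\leqslant3\cdot2^{-m},\qquad w\in F_m.
\]
The inclusion $\Sigma(\cU)\subset\BB(\cK)$ is thus a point-norm limit of nuclear c.c.p.\ maps. It is therefore nuclear, which proves the claim.

Finally, let $y=\sum_wc_ww$ be a finite linear combination of monomials. For large $m$, the first relation in \eqref{eqn: sandwich} gives
\[
\|\pi_m(y)\|\leqslant\|\widehat\sigma_m(y)\|+2^{-m}\sum_w|c_w|\leqslant\|\Sigma(y)\|+2^{-m}\sum_w|c_w|.
\]
Since $\pi_m(y)z\to\pi_\infty(y)$ strongly, we get $\|\pi_\infty(y)\|\leqslant\|\Sigma(y)\|$. Hence $A_\infty$ is a quotient of $\Sigma(\cU)$, and it is exact by Kirchberg's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: dense exact}]
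We first prove (2), and we may assume that $1\in D$. If $S$ is countable, apply Theorem \ref{thm: local} with $A=M$ and a faithful normal state $\varphi$, which forces $z=1$. In general, write $S=\{s_\alpha:\alpha<\omega_1\}$. We define an increasing family of separable exact subalgebras $D_\alpha$, $\alpha<\omega_1$, starting with $D_0=D$. The countable case gives $D_{\alpha+1}\supset D_\alpha$ with $s_\alpha\in D_{\alpha+1}''$. At a countable limit ordinal we take the closure of the union, which is again separable and exact. The closure of $\bigcup_{\alpha<\omega_1}D_\alpha$ has the required properties.

For (1), recall that every von Neumann algebra has a decomposition
\[
M\simeq\prod_jN_j\,\overline{\otimes}\,\BB(\cH_j)
\]
in which the $N_j$ are $\sigma$-finite corners of $M$. Indeed, take a nonzero $\sigma$-finite projection $p$ and a maximal orthogonal family $(p_k)_k$ of projections equivalent to $p$. By comparison and maximality, $q(1-\sum_kp_k)\precsim qp$ for some nonzero central projection $q$. If the family is finite, then $qM$ is $\sigma$-finite. Otherwise $q\sim\sum_kqp_k$, and $qM$ is an amplification of $qpMp$. Zorn's lemma now gives the decomposition.

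Each $N_j$ is weakly exact and has density character at most $\aleph_1$. Its unit ball therefore has an ultraweakly dense subset of cardinality at most $\aleph_1$. By (2), $N_j$ contains an ultraweakly dense exact C$^{*}$-subalgebra $A_j$. The $c_0$-direct sum of the algebras $A_j\otimes\mathbb{K}(\cH_j)$ is exact and ultraweakly dense in $M$.
\end{proof}

The following consequence is due to Isono \cite{Iso13} for separable preduals; see also \cite[Sections 4 and 5]{DP23}. We include the deduction because we need it with no countability assumption.

\begin{cor}\label{cor: upgrade}
If a unital ultraweakly dense C$^{*}$-subalgebra $A$ is weakly exact in $M$, then $M$ is weakly exact.
\end{cor}

\begin{proof}
Let $\pi\colon M\otimes C\to\BB(\cK)$ be normal on $M$ and vanish on $M\otimes J$. Take $y=\sum_kx_k\otimes c_k\in M\odot(C/J)$ and a unit vector $v\in\cK$. Apply Theorem \ref{thm: local} with $D=\mathbb{C}1$, $S=\{x_k\}_k$ and $\varphi=\langle\pi(\,\cdot\otimes1)v,v\rangle$. The ultraweak closure $N$ of $A_\infty$ is semiexact, hence weakly exact. We have $y(z\otimes1)\in N\odot(C/J)$ and $\pi(z\otimes1)v=v$, so
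\[
\|\widetilde\pi(y)v\|=\|\widetilde\pi(y(z\otimes1))v\|\leqslant\|y(z\otimes1)\|_{\min}\leqslant\|y\|_{\min}.\qedhere
\]
\end{proof}

\section{An injective factor with no dense exact subalgebra}

We construct a family of unitaries in which different pairs generate finite groups of independent random sizes through their commutators. An approximation to one of the unitaries can take account of only countably many of these sizes.

Fix a decreasing sequence $(\Lambda_n)_{n\geqslant1}$ of finite index normal subgroups of $\FF_2=\langle a,b\rangle$ with trivial intersection. Let $S_1$ and $S_2$ be disjoint sets of cardinalities $\aleph_1$ and $\aleph_2$, let $\FF$ be the free group on $S_1\cup S_2$, and put $\Delta=S_1\times S_2$. For $e=(s,t)\in\Delta$, let $h_e\colon\FF\to\FF_2$ be the homomorphism that sends $s$ to $a$, $t$ to $b$, and all other generators to $1$. Elements of the commutator subgroup have exponent sum zero in each generator. Hence, for $g\in[\FF,\FF]$,
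\begin{equation}\label{eqn: finite support}
h_{(s,t)}(g)=1\quad\text{unless both $s$ and $t$ occur in $g$.}
\end{equation}

Give $\mathbb{N}=\{1,2,\dots\}$ the probability measure with mass $2^{-n}$ at $n$, and let $(\Omega,\mu)$ be the product space $\mathbb{N}^\Delta$. For $\omega\in\Omega$, define a normal subgroup of $\FF$ by
\[
R_\omega=\{g\in[\FF,\FF]:h_e(g)\in\Lambda_{\omega(e)}\text{ for all }e\in\Delta\}.
\]
By \eqref{eqn: finite support}, for fixed $g$ the condition $g\in R_\omega$ depends on finitely many coordinates of $\omega$. We can therefore define a functional on $L^\infty(\Omega)\odot\mathbb{C}[\FF]$ by
\[
\tau(f\otimes g)=\int_\Omega f(\omega)1_{R_\omega}(g)\,d\mu(\omega).
\]
It is a tracial state, since $1_{R_\omega}$ is the canonical trace of the group $\FF/R_\omega$. Let $(N,\tau)$ be the tracial von Neumann algebra given by the GNS construction. It is generated by a central copy $Z$ of $L^\infty(\Omega)$ and unitaries $u_g$, $g\in\FF$. Its density character is $\aleph_2$, because $L^2(\Omega)$ has dimension $\aleph_2$ and $|\FF|=\aleph_2$.

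\begin{lem}\label{lem: injective}
$N$ is injective.
\end{lem}

\begin{proof}
Let $T\subset S_1\cup S_2$ be finite, and let $\FF_T$ be the subgroup it generates. Let $N_T$ be the von Neumann algebra generated by $Z$ and $\{u_g:g\in\FF_T\}$. Fix integers $n_e\geqslant 1$ for $e$ in the finite set $\Delta_T=\Delta\cap(T\times T)$, and let $q\in Z$ be the indicator of $\{\omega:\omega(e)=n_e\text{ for }e\in\Delta_T\}$. The group
\[
R=\{g\in[\FF_T,\FF_T]:h_e(g)\in\Lambda_{n_e}\text{ for all }e\in\Delta_T\}
\]
is normal in $\FF_T$ and has finite index in $[\FF_T,\FF_T]$. Hence $\FF_T/R$ is amenable. For $g\in R$, \eqref{eqn: finite support} gives $\tau(u_gq)=\tau(q)$, so $u_gq=q$. Thus $N_Tq$ is generated by a representation of the nuclear C$^{*}$-algebra $Z\otimes C^*(\FF_T/R)$, and is injective. The projections $q$ are central and sum to $1$, so $N_T$ is injective. The directed union of the $N_T$ is ultraweakly dense in $N$, and the lemma follows.
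\end{proof}

\begin{lem}\label{lem: obstruction}
Let $M$ be a von Neumann algebra containing $N$ unitally, with a normal conditional expectation $E\colon M\to N$. Then no ultraweakly dense C$^{*}$-subalgebra $A\subset M$ is exact.
\end{lem}

\begin{proof}
We may assume that $1\in A$. Choose freely independent elements $w_1,\dots,w_9$ of $[\FF_2,\FF_2]$. Let $\ell$ be the maximum of their lengths in $a$ and $b$, and put $\eps=1/(4\ell)$. By Kaplansky's density theorem, for each $r\in S_1\cup S_2$ there is a contraction $x_r\in A$ such that
\[
\tau(E(y_r))\leqslant\eps^2,\qquad\text{where }y_r=(x_r-u_r)^*(x_r-u_r)+(x_r-u_r)(x_r-u_r)^*.
\]
Let $E_Z\colon N\to Z$ be the trace preserving conditional expectation. The function $E_Z(E(y_r))\in L^\infty(\Omega)$ depends only on a countable set $\Delta_r\subset\Delta$ of coordinates.

The set $\bigcup_{s\in S_1}\Delta_s$ has cardinality at most $\aleph_1$, so some $t\in S_2$ is not the second coordinate of any of its elements. Since $\Delta_t$ is countable, there is $s\in S_1$ with $(s,t)\notin\Delta_t$. Thus
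\[
e=(s,t)\notin\Delta_s\cup\Delta_t.
\]
Let $p_n\in Z$ be the indicator of $\{\omega:\omega(e)=n\}$. Then $\tau_n=2^n\tau(p_n\,\cdot\,)$ is a tracial state on $N$. Put $\varphi_n=\tau_n\circ E$ and $\|x\|_n=\varphi_n(x^*x)^{1/2}$. By independence of the coordinates,
\begin{equation}\label{eqn: uniform}
\varphi_n(y_r)=\tau(E(y_r))\leqslant\eps^2\qquad\text{for }r\in\{s,t\}\text{ and all }n.
\end{equation}

For $w\in\FF_2$, write $U_w=w(u_s,u_t)$. Let $Y_k\in A$ be the contraction obtained by substituting $x_s,x_s^*,x_t,x_t^*$ for $a,a^{-1},b,b^{-1}$ in $w_k$. We have $\|x'xu\|_n\leqslant\|x'\|\|x\|_n$ for $x,x'\in M$ and unitaries $u\in N$. A telescoping sum and \eqref{eqn: uniform} therefore give $\|Y_k-U_{w_k}\|_n\leqslant\ell\eps=1/4$, and so
\begin{equation}\label{eqn: correlation}
\operatorname{Re}\varphi_n(U_{w_k}^*Y_k)\geqslant3/4,\qquad1\leqslant k\leqslant9,\ n\geqslant1.
\end{equation}

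By \eqref{eqn: finite support}, $\tau_n(U_w)=1_{\Lambda_n}(w)$ for $w\in[\FF_2,\FF_2]$. Hence the elements $p_nU_w$, $w\in[\FF_2,\FF_2]$, form a finite group, and they span a finite dimensional C$^{*}$-algebra $N_n$ with unit $p_n$. Fix a free ultrafilter $\mathcal{W}$ on $\mathbb{N}$, and put
\[
C=\prod_nN_n^{\op},\qquad J=\Big\{(c_n^{\op})_n\in C:\lim_{n\to\mathcal{W}}\tau_n(c_n^*c_n)=0\Big\}.
\]
The left and right actions on $L^2(N,\tau_n)$ define a representation of $N\otimes N_n^{\op}$, because $N_n$ is finite dimensional. Consequently
\[
\nu\big(x\otimes(c_n^{\op})_n\big)=\lim_{n\to\mathcal{W}}\tau_n(E(x)c_n)
\]
defines a state on $A\otimes C$. It vanishes on $A\otimes J$ by the Cauchy--Schwarz inequality. For the unitaries $v_k=((p_nU_{w_k}^*)^{\op})_n\in C$, \eqref{eqn: correlation} gives
\begin{equation}\label{eqn: lower}
\operatorname{Re}\nu\Big(\sum_{k=1}^9Y_k\otimes v_k\Big)\geqslant\frac{27}{4}>6.
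\end{equation}

The limit of the traces $\tau_n$ is a faithful trace on $C/J$. Since $\bigcap_n\Lambda_n=\{1\}$, it vanishes on all nontrivial group words in the images $\dot v_k$ of the $v_k$. We may thus identify the $\dot v_k$ with the canonical generators $\lambda(g_k)$ of $C^*_\lambda(\FF_9)$. Let $q_k^{\pm}$ be the projection of $\ell^2\FF_9$ onto the words beginning with $g_k^{\pm1}$. These projections are mutually orthogonal, and $\lambda(g_k)=q_k^+\lambda(g_k)+\lambda(g_k)q_k^-$. It follows that
\[
\Big\|\sum_kY_k\otimes\dot v_k\Big\|_{\min}\leqslant\Big\|\sum_kY_k^*Y_k\Big\|^{1/2}+\Big\|\sum_kY_kY_k^*\Big\|^{1/2}\leqslant6.
\]
If $A$ were exact, then $\nu$ would factor through $A\otimes(C/J)$, contradicting \eqref{eqn: lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: counterexample}]
Let $\cR=\big(\overline{\bigotimes}_{\mathbb{Z}}(N,\tau)\big)\rtimes\mathbb{Z}$ be the crossed product by the Bernoulli shift. It is a II$_1$ factor of density character $\aleph_2$. It is injective by Lemma \ref{lem: injective}, since injectivity passes to infinite tensor products and to crossed products by $\mathbb{Z}$. There is a trace preserving conditional expectation from $\cR$ onto a copy of $N$. Lemma \ref{lem: obstruction} therefore applies to $\cR$, and to every von Neumann algebra with a normal conditional expectation onto $\cR$.
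\end{proof}

\section{Weak exactness and semiexactness of amalgamated free products}

We first show that the relations \eqref{eqn: first letter} force a representation to factor through the reduced amalgamated free product. A universal property of this kind was found by Hasegawa \cite{Has16}. We give a direct proof of the form that we need.

\begin{lem}\label{lem: universal}
Let $A=*_D(A_i,E_i)_{i\in I}$ be as in Section \ref{sec: afp}, and let $\pi_i\colon A_i\to\BB(\cK)$ be representations that agree on $D$. Suppose that $P_i\in\BB(\cK)$, $i\in I$, are mutually orthogonal projections that commute with the image of $D$ and satisfy
\[
P_i^\perp\pi_i(x)P_i^\perp=\pi_i(E_i(x))P_i^\perp,\qquad x\in A_i.
\]
Then the $\pi_i$ extend to a representation of $A$.
\end{lem}

\begin{proof}
Let $\mathfrak{A}$ be the full amalgamated free product, and let $\pi$ be its representation on $\cK$ determined by the $\pi_i$. Let $\cK_{\red}$ be the set of vectors annihilated by the kernel of $\mathfrak{A}\to A$. This is a closed $\pi(\mathfrak{A})$-invariant subspace, and we must show that it equals $\cK$. The relations give $\pi(A_i^o)P_i^\perp\cK\subset P_i\cK\subset P_j^\perp\cK$ for $j\neq i$. Hence, for a reduced word,
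\begin{equation}\label{eqn: ping pong}
\pi(x_1\cdots x_n)P_{i_n}^\perp\cK\subset P_{i_1}\cK.
\end{equation}

Let $\mathcal{Y}_i$ be the closed span of $\pi(A_i^o)P_i^\perp\cK$. Put $\mathcal{Z}_i=P_i\cK\ominus\mathcal{Y}_i$ and $\mathcal{Z}_\emptyset=(1-\sum_iP_i)\cK$. By \eqref{eqn: ping pong}, the vector functional of any $v\in\mathcal{Z}_\emptyset$ vanishes on reduced words. It therefore factors through $E\colon A\to D$, and $v\in\cK_{\red}$.

The space $\mathcal{Z}_i$ is the orthogonal complement of $\pi(A_i)P_i^\perp\cK$, so it is $A_i$-invariant. A reduced word involving an index other than $i$ has the form $ax'b$, where $a,b\in A_i$ and $x'$ is a reduced word whose first and last indices differ from $i$. By \eqref{eqn: ping pong}, $\pi(x')\mathcal{Z}_i$ is orthogonal to $\mathcal{Z}_i$. Thus the vector functional of any $v\in\mathcal{Z}_i$ factors through $E_{A_i}\colon A\to A_i$. We conclude that
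\[
\mathcal{Z}:=\mathcal{Z}_\emptyset\oplus\bigoplus_i\mathcal{Z}_i\subset\cK_{\red}.
\]

For $n\geqslant1$, define $C_n\colon\cF\otimes_D\cK\to\cK$ to be zero on the complement of $\cF_n\otimes_D\cK$, and by
\[
C_n(\hat x_1\otimes\cdots\otimes\hat x_n\otimes v)=\pi(x_1\cdots x_n)P_{i_n}^\perp v
\]
on reduced words of length $n$. Inner products of the vectors on the right can be computed one letter at a time. They vanish if the first indices differ, by \eqref{eqn: ping pong}. If the first letters $x_1,y_1$ both lie in $A_i^o$, then the relations replace $y_1^*x_1$ by $E_i(y_1^*x_1)$. This shows that $C_n$ is a well-defined partial isometry with initial space
\[
\bigoplus_{i_1\neq\cdots\neq i_n}\cE_{i_1}^o\otimes_D\cdots\otimes_D\cE_{i_n}^o\otimes_DP_{i_n}^\perp\cK.
\]
Let $\cK_n$ be its range. Then $\cK\ominus\cK_1=\mathcal{Z}$. The $D$-invariant decompositions $P_i^\perp\cK=P_i^\perp\mathcal{Z}\oplus\bigoplus_{j\neq i}\mathcal{Y}_j$ split the initial space of $C_n$ into two orthogonal parts. The first is mapped into $\cK_{\red}$, and the second onto $\cK_{n+1}$. Hence $\cK_{n+1}\subset\cK_n$ and $\cK_n\ominus\cK_{n+1}\subset\cK_{\red}$ for all $n$.

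It remains to treat $\bigcap_n\cK_n$. Let $\lambda$ be the representation of $\mathfrak{A}$ on $\cF\otimes_D\cK$, which factors through $A$. Put $W_{i,n}=P_i^\perp C_n+P_iC_{n+1}$. Under the identification $\cF\simeq\cE_i\otimes_DP_i^\perp\cF$, this operator is supported on $\cE_i\otimes_DP_i^\perp\cF_n\otimes_D\cK$, where it is given by
\[
W_{i,n}(\hat x\otimes\zeta)=\pi(x)C_n\zeta,\qquad x\in A_i,\quad\zeta\in P_i^\perp\cF_n\otimes_D\cK.
\]
One checks this separately for $x\in D$ and $x\in A_i^o$. It follows that $W_{i,n}\lambda(x)=\pi(x)W_{i,n}$ for $x\in A_i$.

Now let $V_m=m^{-1/2}\sum_{n=1}^mC_n$. The initial spaces of the $C_n$ are orthogonal, so $V_mV_m^*=m^{-1}\sum_{n=1}^mC_nC_n^*\leqslant1$. Moreover,
\[
\Big\|V_m-m^{-1/2}\sum_{n=1}^mW_{i,n}\Big\|=m^{-1/2}\|P_i(C_1-C_{m+1})\|\leqslant2m^{-1/2}.
\]
Therefore $\|V_m\lambda(x)-\pi(x)V_m\|\to0$ for $x\in\bigcup_iA_i$, and hence for all $x\in\mathfrak{A}$. If $x$ is in the kernel of $\mathfrak{A}\to A$ and $v\in\bigcap_n\cK_n$, then $\pi(x)v=\pi(x)V_mV_m^*v\to0$. Thus $v\in\cK_{\red}$.
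\end{proof}

\begin{thm}\label{thm: afp subalgebra}
In the setting of Theorem \ref{thm: afp}, suppose that every $M_i$ is weakly exact. Then $A=*_B(M_i,E_i)_{i\in I}$ is weakly exact in $M$.
\end{thm}

\begin{proof}
Let $J$ be an ideal in a unital C$^{*}$-algebra $C$, and put $Q=C/J$. Let $\pi\colon A\otimes C\to\BB(\cK_0)$ be a representation that vanishes on $A\otimes J$ and whose restriction to $A$ extends normally to $M$.

Let $\mathcal{D}\subset\BB(\cF)$ be the C$^{*}$-algebra generated by $A$ and the projections $P_i$. By the theorems of Arveson and Stinespring, there is a representation $\rho$ of $\mathcal{D}\otimes C$ on a Hilbert space $\cK\supset\cK_0$ such that $\rho|_{A\otimes C}$ restricts to $\pi$ on $\cK_0$, and $\rho(\mathcal{D}\otimes1)\cK_0$ spans a dense subspace of $\cK$. Since $\rho(1\otimes J)$ annihilates $\cK_0$ and commutes with $\rho(\mathcal{D}\otimes1)$, it is zero. We write $xv$ for $\rho(x\otimes1)v$, and we claim that every $M_i$ acts normally on $\cK$.

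For $N=B$ or $N=M_i$, let $\cK^N$ be the set of vectors whose vector functional is normal on $N$. This is the normal part of the representation of $N$. It is a closed subspace, invariant under $N$ and under all operators commuting with $N$ \cite[Section III.2]{Tak79}. Put $\cK_{\nor}=\bigcap_i\cK^{M_i}$, and note that $\cK_0\subset\cK_{\nor}$. By \eqref{eqn: first letter} and the normality of $E_j$,
\[
\cK^B\cap P_j^\perp\cK\subset\cK^{M_j}\subset\cK^B,\qquad j\in I.
\]
Since $P_i\leqslant P_j^\perp$ for $j\neq i$, this implies $\cK^{M_i}\cap P_i\cK\subset\cK_{\nor}$. For $v\in\cK_{\nor}$ we deduce the following.
\begin{enumerate}
\item[(a)] $P_iv\in\cK_{\nor}$. Indeed, $P_i^\perp v\in\cK^B\cap P_i^\perp\cK\subset\cK^{M_i}$, so $P_iv=v-P_i^\perp v$ lies in $\cK^{M_i}\cap P_i\cK$.
\item[(b)] If $v\in P_i^\perp\cK$ and $x\in M_i^o$, then $xv\in\cK^{M_i}\cap P_i\cK\subset\cK_{\nor}$.
\end{enumerate}

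Let $\mathcal{G}$ be the linear span of $\cK_0$ and the spaces $P_i\cK_0$. It is invariant under $B$ and the $P_j$. Let $\cK'$ be the closed span of $\mathcal{G}$ and the vectors
\begin{equation}\label{eqn: created vectors}
x_1\cdots x_nv,\qquad x_1\cdots x_n\text{ a reduced word},\quad v\in P_{i_n}^\perp\mathcal{G}.
\end{equation}
By (a) and repeated use of (b), $\cK'\subset\cK_{\nor}$. Each vector in \eqref{eqn: created vectors} lies in $P_{i_1}\cK$, so $\cK'$ is invariant under the $P_j$.

Next, $\cK'$ is the closed span of $A\mathcal{G}$. To see this, let $x=x_1\cdots x_n$ be a reduced word and $v\in\cK_0$. Then $xv\in\cK_0$. If $i\neq i_n$, then $xP_iv$ has the form \eqref{eqn: created vectors}, and $xP_{i_n}v=xv-xP_{i_n}^\perp v$ also lies in $\cK'$. Therefore $\cK'$ is invariant under $\mathcal{D}$. As it contains $\cK_0$, it equals $\cK$, and the claim follows.

By weak exactness of $M_i$, the restriction of $\rho$ to $M_i\otimes C$ induces a representation $\pi_i$ of $M_i\otimes Q$ on $\cK$. These representations agree on $B\otimes Q$. Together with the projections $\rho(P_i\otimes1)$, they satisfy the hypotheses of Lemma \ref{lem: universal} for the expectations $E_i\otimes\id_Q$. By \eqref{eqn: tensor}, they extend to a representation of $A\otimes Q$. Its restriction to $\cK_0$ extends $\widetilde\pi$, so $\widetilde\pi$ is min-continuous.
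\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: afp}]
If every $M_i$ is weakly exact, then $M$ is weakly exact by Theorem \ref{thm: afp subalgebra} and Corollary \ref{cor: upgrade}. The converse holds because each $M_i$ is the range of a normal conditional expectation on $M$. This proves (1), and (2) follows from Theorem \ref{thm: dense exact}(1).

For (3), let $M$ be the tracial free product of $L\mathbb{Z}$ and the factor $\cR$ of Theorem \ref{thm: counterexample}. Both free components are injective, and $M$ has density character $\aleph_2$. Since $M$ has a normal conditional expectation onto $\cR$, it contains no ultraweakly dense exact C$^{*}$-subalgebra.
\end{proof}

\begin{rem}
Suppose that $B$ is finite dimensional and that the $M_i$ are weakly exact with separable preduals. Theorem \ref{thm: dense exact}(2) gives ultraweakly dense exact subalgebras $A_i\subset M_i$ containing $B$. Then, for any index set $I$, the algebra $M$ is the ultraweak closure of $*_B(A_i,E_i|_{A_i})_{i\in I}$, which is exact by \cite{Dyk04}. For general $B$, we do not know whether the dense exact subalgebra in Theorem \ref{thm: afp}(2) can be chosen to be a reduced amalgamated free product of subalgebras of the $M_i$. Our construction does not give invariance under the conditional expectations.
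\end{rem}

\begin{proof}[Proof of Corollary \ref{cor: permanence}]
The algebra $M$ is weakly exact by \cite{Kir95a}. Hence so is the range of any normal conditional expectation on $M$. HNN extensions of $M$ with respect to faithful normal conditional expectations are weakly exact by \cite[Corollary 1.2]{Toy24}. All these algebras have separable preduals, so they are semiexact by Theorem \ref{thm: dense exact}. For the last assertion, $C^*_\lambda(\Gamma)$ is exact and ultraweakly dense in $L\Gamma$, and every von Neumann subalgebra of $L\Gamma$ is the range of a normal conditional expectation.
\end{proof}

\end{document}
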